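# Soliton resolution for Schrödinger equations with a point nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional Schrödinger equation, classical or fractional, with a nonlinearity concentrated at one point. For a class of nonlinearities containing all polynomials and all powers, every solution that is bounded in the energy space is asymptotic to a solitary wave plus a free wave, in the homogeneous energy norm and uniformly in space. This settles the global attraction problem for the Schrödinger equation coupled to a nonlinear oscillator. For the classical equation the remainder also tends to zero in $H^1$, outside two explicit exceptional cases. The result fails for general smooth nonlinearities. The main step is a Liouville theorem for the Abel–Volterra charge equation in complex time.

## 1. Introduction

Let $s>1/2$ and $H=(-\Delta)^s$ on $\mathbb R$. We study
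$$i\partial_t\psi=H\psi-F(\psi(t,0))\,\delta,\qquad F(z)=a(|z|^2)z. \tag{1}$$

Call $a$ **admissible** if $a=A/B$, where $A,B$ are finite real linear combinations of powers $\rho^\sigma$ with real $\sigma\ge0$, and $B$ has no zero on $[0,\infty)$. Polynomials, sums of powers and saturable nonlinearities such as $\rho/(1+\rho)$ are admissible. For such $a$ we have $\rho a'(\rho)\to0$ as $\rho\to0$, so $F$ is $C^1$.

A **bounded solution** is a solution $\psi\in C([0,\infty);H^s)$ with $\sup_t\|\psi(t)\|_{H^s}<\infty$. The energy is
$$E(\psi)=\|\psi\|_{\dot H^s}^2-W(|\psi(0)|^2),\qquad W(\rho)=\int_0^\rho a .$$
If $W(\rho)\le C(1+\rho^p)$ for some $0\le p<2s$, every datum in $H^s$ gives a bounded solution (Lemma 4).

Put
$$\alpha=1-\frac1{2s},\qquad \kappa=\frac1{2s\sin(\pi/2s)},\qquad G_\omega=(H+\omega)^{-1}\delta .$$
Then $G_\omega(0)=\kappa\omega^{-\alpha}$. The nonzero solitary waves are $e^{i\omega t}\phi_c$, where
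$$\phi_c=F(c)G_\omega,\qquad c=\phi_c(0)\ne0,\qquad \omega^\alpha=\kappa a(|c|^2)>0 .$$
Let $\mathcal S$ consist of these $\phi_c$ and $0$.

### The problem and previous results

For $s=1$, Buslaev, Komech, Kopylova and Stuart [3] proved that solutions starting near a suitable solitary wave, in a weighted norm, split into a solitary wave and a free wave. The case of an internal mode is treated in [11]. The introduction of [3] poses the open problem of proving such asymptotics for *every* finite energy solution.

For the Klein–Gordon analogue with polynomial $a$, Komech and Komech [9] proved that all solutions converge to the set of solitary waves in local norms. Their proof uses the Titchmarsh convolution theorem. It does not apply to (1), whose spectral gap is a half-line [8, Remark 3.12]. Comech's rigidity theorem for NLS [5] likewise assumes compact time spectrum. Convergence to a single frequency is listed as open in [12], even for Klein–Gordon.

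The large-data asymptotic results for (1) that I know of concern regimes in which no soliton appears. Scattering holds for mass-supercritical powers below the ground state threshold [1] and for the defocusing cubic equation [7]. For localized time-dependent potentials, Soffer and Stewart [13] obtain a free wave, a part with localized energy and a remainder $o_{\dot H^1}(1)$. Tao [14] obtained a similar decomposition for the radial cubic NLS in three dimensions. These decompositions do not identify the localized part.

### New results

Write $\|u\|_X=\|u\|_{\dot H^s}+\|u\|_{L^\infty}$.

**Theorem 1.** *Let $s>1/2$, let $a$ be admissible, and let $\psi$ be a bounded solution. There is $\psi_+\in H^s$ with the following properties as $t\to\infty$.*

*(a) $\inf_{\phi\in\mathcal S}\|\psi(t)-e^{-itH}\psi_+-\phi\|_X\to0$.*

*(b) Suppose that $a$ is not the focusing mass-critical power $b\rho^{2s-1}$, $b>0$. Then there are $\phi_+\in\mathcal S$ and a real $C^1$ function $\theta$ such that*
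$$\psi(t)=e^{i\theta(t)}\phi_++e^{-itH}\psi_++r(t),\qquad \|r(t)\|_X\to0 .$$
*Moreover $E(\psi)=E(\phi_+)+\|\psi_+\|_{\dot H^s}^2$. If $\phi_+\neq0$, then $\dot\theta(t)$ tends to the frequency of $\phi_+$.*

Free waves tend to zero in $L^\infty$ and in $H^s_{\rm loc}$, by van der Corput's lemma and density. So (a) contains global attraction to $\mathcal S$ in local energy norms.

The next theorem shows that the remainder also carries no mass.

**Theorem 2.** *In Theorem 1(b), let $s=1$ and $\rho_+=|\phi_+(0)|^2$. Then $\|r(t)\|_{H^1}\to0$, except possibly in the following cases:*

- *(E1) $\rho_+>0$ and $\rho_+a'(\rho_+)/a(\rho_+)\in[1/\sqrt2,1]$;*
- *(E2) $\rho_+=0$ and $a(\rho)\sim b\rho^\sigma$ as $\rho\to0$, with $b>0$ and $0<\sigma\le1$.*

For example, soliton resolution in $H^1$ holds:

- for **all** $H^1$ data if $a=b-\rho^\sigma$ with $b\in\mathbb R$, $\sigma>0$ (this includes the Ginzburg–Landau oscillator), or if $a=b+\rho^\sigma$ with $b>0$, $0<\sigma\le1/\sqrt2$;
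- for all data of negative energy if $a=\rho^\sigma$, $0<\sigma<1/\sqrt2$, since then $\phi_+\ne0$;
- for all bounded solutions if $a=\rho^\sigma$, $\sigma>1$.

In cases (E1) and (E2), I prove convergence in $X$, hence in $L^p$ for all $p>2$, but not in $L^2$. No rate is claimed, for $r$ or for $\dot\theta$.

Some structural hypothesis on $a$ is necessary.

**Theorem 3.** *For each $s>1/2$ there is a bounded $a\in C^\infty([0,\infty))$ with $a'>0$ for which (1) has a time-periodic $H^s$ solution with $|\psi(t,0)|$ nonconstant. The conclusion of Theorem 1(a) fails for this solution.*

### Method

We start from the key idea of Carlone, Finco and Tentarelli [4], which goes back to Adami and Teta [2] for $s=1$. The dynamics reduces to a Volterra equation for the charge $q(t)=\psi(t,0)$, and its Abel kernel gains a fixed order $\alpha$ at each step of a bootstrap. From [9] we take the use of limit trajectories, whose time spectrum avoids the continuous spectrum.

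The new step is to run the charge equation and its bootstrap in **complex time**. Along a limit trajectory, $V=a(|q|^2)$ extends meromorphically to $\mathbb C$. The charge equation rules out poles, and Liouville's theorem makes $V$ constant. This replaces the Titchmarsh theorem.

## 2. Preliminaries

We use the unitary Fourier transform in both space and time. The *spectrum* of a function of time is the support of its Fourier transform. The Poisson kernel of the upper half-plane $\mathbb C_+$ is $P_y$. Standard facts on Hardy spaces are in [6, Ch. II].

The Hilbert transform is bounded on $L^2(|\lambda|^{2m}d\lambda)$ for $|m|<1/2$. This has two consequences for such $m$.

**(H1)** Multiplication by $1_{(t,\infty)}$ is bounded on $\dot H^m(\mathbb R)$, uniformly in $t$. By density of $C_c^\infty$, it tends strongly to $0$ as $t\to\infty$.

**(H2)** The operator with kernel $(\lambda+\lambda')^{-1}$ is bounded on $L^2((0,\infty),\lambda^{2m}d\lambda)$.

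For a solution with datum $\psi_0$, put $q(t)=\psi(t,0)$ and $f=F(q)$, both extended by zero to $t<0$. Duhamel's formula reads
$$e^{it|k|^{2s}}\hat\psi(t,k)=\hat\psi_0(k)+i\,\widehat{1_{[0,t]}f}\,(-|k|^{2s}). \tag{2}$$
Evaluation at $x=0$ gives the charge equation of [4]:
$$q(t)=(e^{-itH}\psi_0)(0)+c_s\int_0^t(t-\tau)^{\alpha-1}f(\tau)\,d\tau,\qquad c_s=\frac i{2\pi}\int_{\mathbb R} e^{-i|k|^{2s}}dk. \tag{3}$$

**Lemma 4.** *Solutions in $C_tH^s$ exist locally, are unique, and conserve $\|\psi\|_2$ and $E$. If $W(\rho)\le C(1+\rho^p)$ with $0\le p<2s$, they are global and bounded.*

*Proof.* We follow the argument of [10] for $s=1$. Equation (3) and the singular Gronwall inequality give uniqueness, even among weakly continuous $H^s$-valued solutions.

First cut $a$ off smoothly for large $\rho$, so that $F$ and $W$ are bounded. Let $\Pi_n$ be the Fourier projection onto $[-n,n]$. The ODE
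$$i\dot\psi_n=H\psi_n-F(\psi_n(t,0))\Pi_n\delta,\qquad \psi_n(0)=\Pi_n\psi_0,$$
in $\Pi_nL^2$ conserves mass and energy. Thus $\psi_n$ is bounded in $H^s$ and $\dot\psi_n$ is bounded in $H^{-s}$. A subsequence converges weakly in $H^s$, at each time, to a solution whose mass and energy do not exceed their initial values. Time reversal and uniqueness give equality. The $H^s$ norm is then continuous in time, so the solution is strongly continuous.

By uniqueness, these statements hold for the original $a$ as long as $q$ stays bounded. The last claim follows from the conservation laws and the inequality $|q|^2\le C\|\psi\|_2^{2\alpha}\|\psi\|_{\dot H^s}^{1/s}$. ∎

## 3. A Liouville theorem

For $m>0$ write
$$I_mf(z)=\frac1{\Gamma(m)}\int_0^\infty y^{m-1}f(z+iy)\,dy .$$
In this section $q$ and $f$ are functions of complex time.

**Theorem 5.** *Let $0<\alpha<1$ and let $a$ be admissible. Let $f$ be holomorphic in $\mathbb C_+$ and continuous on $\overline{\mathbb C_+}$, with $|f(z)|\le C(1+\operatorname{Im}z)^{-\beta}$ for some $\beta>\alpha$. Put $q=I_\alpha f$, and suppose that $f=a(|q|^2)q$ on $\mathbb R$. Then either $q\equiv0$, or $q(z)=ce^{i\omega z}$ with $\omega>0$ and $\omega^\alpha=a(|c|^2)$.*

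*Proof.* The function $q$ is bounded, holomorphic and continuous up to $\mathbb R$, and it tends to zero as $\operatorname{Im}z\to\infty$. Assume $q\not\equiv0$ and put $V=f/q$.

Let $0\le\operatorname{Im}z\le\operatorname{Im}b$ and put $\zeta=i(z-b)$, so that $\operatorname{Re}\zeta\ge0$. By Cauchy's theorem we may replace the vertical ray from $z$ by the segment $[z,b]$ followed by the vertical ray from $b$. With principal powers, this gives
$$\Gamma(\alpha)q(z)=\zeta^\alpha\int_0^1\vartheta^{\alpha-1}f\big(z+\vartheta(b-z)\big)\,d\vartheta+\int_0^\infty(y+\zeta)^{\alpha-1}f(b+iy)\,dy. \tag{4}$$

**Step 1: $V$ extends meromorphically to $\mathbb C$, with no real poles.**

We claim that at each $t_0\in\mathbb R$ there are an integer $m\ge0$ and $c\ne0$ such that
$$q(z)=c(z-t_0)^m(1+o(1)),\qquad f(z)=O(|z-t_0|^m)\qquad(z\to t_0,\ z\in\overline{\mathbb C_+}). \tag{5}$$
Take $t_0=0$ and define $N(p)=\sup_{t\ne0}|t|^{-p}|q(t)|$ for $p\ge0$. The set where $N$ is finite is an interval containing $0$.

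We use the following form of the Phragmén–Lindelöf principle. Let $u$ be holomorphic in $\mathbb C_+$, continuous up to $\mathbb R$ and of polynomial growth. If $|u(t)|\le M|t|^p$ on $\mathbb R$, then $|u(z)|\le M|z|^p$ in $\mathbb C_+$. This is the principle for a strip, applied to $e^{-pw}u(e^w)$.

Suppose $N(p)<\infty$ and $n-1<p+\alpha<n$ for an integer $n\geq1$. On $\mathbb R$ we have $|f|\le K|q|$ for a constant $K$. Hence $|f(z)|\le KN(p)|z|^p$ in $\overline{\mathbb C_+}$. Apply (4) with $b=0$ and $z=t\in\mathbb R$. The modulus of the first term is at most
$$KN(p)\,\mathrm B(\alpha,p+1)\,|t|^{p+\alpha},$$
where $\mathrm B$ is the beta function.

In the second term write $(y+it)^{\alpha-1}=y^{\alpha-1}(1+it/y)^{\alpha-1}$. Let $R_n(x)$ be the remainder of $(1+ix)^{\alpha-1}$ after its Taylor polynomial of degree $n-1$. Put $c_n=\prod_{j=1}^n(1-\alpha/j)$, which decreases to $0$. Taylor's theorem gives $|R_n(x)|\le c_n|x|^n$ for real $x$. Combining this with the same bound for $R_{n-1}$ gives
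$$|R_n(x)|\le2c_{n-1}\min(|x|^n,|x|^{n-1}).$$
The integrals $\int_0^\infty y^{\alpha-1-j}f(iy)\,dy$ converge for $0\le j\le n-1$. Therefore there is a polynomial $T$ of degree at most $n-1$ with
$$|q(z)-T(z)|\le\varepsilon(p)N(p)|z|^{p+\alpha}, \tag{6}$$
$$\varepsilon(p)=\frac K{\Gamma(\alpha)}\Big[\mathrm B(\alpha,p+1)+\frac{2c_{n-1}}{p+\alpha-n+1}+\frac{2c_{n-1}}{n-p-\alpha}\Big].$$
This holds on $\mathbb R$, and hence on $\overline{\mathbb C_+}$.

If $T\ne0$ for some such $p$, its lowest term $cz^m$ gives the first half of (5). Then $N(m)<\infty$, which gives the second half.

Otherwise $N(p+\alpha)\le\varepsilon(p)N(p)$ for all such $p$, so $N$ is finite everywhere. Along $p=n-\frac12-\alpha$, $n\to\infty$, we have $\varepsilon(p)\to0$. But $\log N$ is convex, so $N(p+\alpha)/N(p)\ge N(\alpha)/N(0)>0$. This contradiction proves (5).

By (5), real zeros of $q$ are isolated among its zeros in $\overline{\mathbb C_+}$, and $V$ is bounded near each real point. Away from these zeros, $V=a(|q|^2)$ is real on $\mathbb R$. Schwarz reflection and removal of bounded singularities complete Step 1. Note that $V(\bar z)=\overline{V(z)}$.

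**Step 2: $V$ has no poles.**

Suppose it has one. Choose a pole $z_0=t_0-iy_0$, $y_0>0$, with no other pole on $[z_0,t_0]$. Let $\Omega$ be the open convex quadrilateral with vertices $z_0$, $t_0\pm\eta$ and $b=t_0+i\eta$. Take $0<\eta<y_0$ so small that $z_0$ is the only pole in $\overline\Omega$.

*Continuation of $q$.* With $f=Vq$, formula (4) is a linear Volterra equation for $q$ in $\Omega$. Its last term is a known bounded holomorphic function there. On a set $\Omega\cap\{\operatorname{Im}z>-y_0+\epsilon\}$ we have $|V|\le M$ for some $M$. The $j$-th term of the Neumann series is bounded on this set by
$$C\,\frac{(M|z-b|^\alpha)^j}{\Gamma(j\alpha+1)}.$$
So the series defines a holomorphic solution in $\Omega$, bounded away from $z_0$. The same estimate gives uniqueness of bounded solutions on $\Omega\cap\mathbb C_+$.

Thus $q$ and $f=Vq$ extend holomorphically to $\Omega\cup\mathbb C_+$. This domain is invariant under upward translations. Reversing the contour deformation shows that $q=I_\alpha f$ throughout it.

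Cauchy's estimate gives $f'(z+iy)=O(y^{-1-\beta})$ as $y\to\infty$. By Fubini's theorem, $I_{1-\alpha}q'=I_1f'=if$. That is,
$$f=-iI_{1-\alpha}q'\quad\text{in }\Omega\cup\mathbb C_+. \tag{7}$$

*A polynomial bound.* The function $\rho(z)=q(z)\overline{q(\bar z)}$ is holomorphic in $\Omega$ and equals $|q|^2$ on $\Omega\cap\mathbb R$. Write $A=\sum_{j=0}^JA_j\rho^{\sigma_j}$ and $B=\sum_{j=0}^JB_j\rho^{\sigma_j}$, where $0=\sigma_0<\dots<\sigma_J$, $B_0\ne0$ and $(A_J,B_J)\ne(0,0)$. Since $V$ is not constant, $J\ge1$.

Continue the identity $A(\rho)=VB(\rho)$ from the real axis along paths in the connected set $\Omega\setminus\rho^{-1}(0)$. At each point of this set, for some value of $\log\rho$,
$$\sum_{j=0}^J(A_j-B_jV)\rho^{\sigma_j}=0. \tag{8}$$
The exponents are real, so $|\rho^{\sigma_j}|=|\rho|^{\sigma_j}$ on every branch. Near $z_0$ the quantity $|A_J-B_JV|$ is bounded below. Hence, near $z_0$, either $|\rho|\le1$ or $|\rho|^{\sigma_J-\sigma_{J-1}}\le C|V|$.

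The factor $\overline{q(\bar z)}$ is holomorphic and not identically zero in a full neighbourhood of $z_0$, so it vanishes there to finite order. It follows that, for some $N\ge0$ and $\epsilon>0$,
$$|q(z)|\le C(1+d^{-N})\quad\text{in }\Sigma_\epsilon=\{|\operatorname{Re}(z-z_0)|<\epsilon d\},\qquad d=\operatorname{Im}(z-z_0). \tag{9}$$

*Bootstrap.* By (9) and Cauchy's estimate, $|q'|\le C(d^{-1}+d^{-N-1})$ in $\Sigma_{\epsilon/2}$. By (7), $|f|\le C(d^{-\alpha}+d^{-N-\alpha})$ there. Near $z_0$ in this sector we have $|1/V|\le Cd$, so
$$|q|=|f/V|\le C\big(d^{1-\alpha}+d^{-N+1-\alpha}\big).$$
Thus (9) holds in $\Sigma_{\epsilon/2}$ with $N$ replaced by $\max(N-1+\alpha,0)$. After finitely many steps $N=0$, and one more step gives $q(z_0+id)\to0$ as $d\downarrow0$.

Hence $\rho(z_0+id)\to0$. By (8), $V\to A_0/B_0$ along those points $z_0+id$ where $\rho\ne0$. This contradicts the pole at $z_0$.

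**Step 3: $V$ is constant.**

Write the canonical factorization of $q\in H^\infty(\mathbb C_+)$ as $q=e^{i\omega_0z}\,\mathcal B\,\mathcal I\,\mathcal O$. Here $\omega_0\ge0$, $\mathcal B$ is a Blaschke product, $\mathcal O$ is outer, and $\mathcal I$ is the inner function of a singular measure on $\mathbb R$.

Since $q$ is continuous up to $\mathbb R$, this measure is carried by the discrete set of real zeros of $q$. An atom at $t_0$ would force $|q(t_0+iy)|\le Ce^{-c/y}$, contrary to (5). So $\mathcal I=1$.

If $\omega_0>0$, Cauchy's estimate gives $|q'(z)|\le Ce^{-\omega_0\operatorname{Im}z}$ for $\operatorname{Im}z\ge1$, and (7) gives the same bound for $f$. In all cases, therefore, $e^{-i\omega_0z}f\in H^\infty$. By Step 2 this function is divisible by $\mathcal B$.

So $V$ is an $H^\infty$ function divided by an outer function, and it is bounded on $\mathbb R$. Smirnov's maximum principle shows that $V$ is bounded in $\mathbb C_+$. By symmetry $V$ is a bounded entire function, hence a real constant.

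On $(0,\infty)$ we have $\hat q=\lambda^{-\alpha}\hat f$, so $(\lambda^\alpha-V)\hat q=0$ there. The spectrum of $q$ therefore contains at most $0$ and one point $\omega>0$ with $\omega^\alpha=V$. As $q$ is bounded, $q=c_0+ce^{i\omega z}$. Decay as $\operatorname{Im}z\to\infty$ gives $c_0=0$. ∎

## 4. Proof of Theorem 1

Let $\psi$ be a bounded solution, with $q,f$ as in Section 2. For $u\in L^\infty+L^2$ and $\lambda>0$ put
$$u_t(\tau)=1_{\tau>0}\,u(t+\tau),\qquad \mathcal L_tu(\lambda)=\frac1{\sqrt{2\pi}}\int_0^\infty e^{-\lambda y}(P_y*u)(t)\,dy .$$
Define $v(t)$ by $\hat v(t,k)=\mathcal L_tf(|k|^{2s})$.

**Lemma 6.** *We have $f=g+h$, where $g\in L^2$ and $h$ has spectrum in $[0,\infty)$. There is $\psi_+\in H^s$ such that*
$$\|\psi(t)-e^{-itH}\psi_+-v(t)\|_{H^s}\to0 .$$
*Moreover $v(t)$ is bounded in $H^s$ for $t\geq0$.*

*Proof.* Let $Y=\dot H^{-\alpha/2}\cap\dot H^{(1-\alpha)/2}\subset L^2(\mathbb R)$. The substitution $\lambda=|k|^{2s}$ gives
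$$\int_{\mathbb R}(1+|k|^{2s})\,|\hat u(\pm|k|^{2s})|^2dk=\frac1s\int_0^\infty\lambda^{-\alpha}(1+\lambda)\,|\hat u(\pm\lambda)|^2d\lambda. \tag{10}$$
By (2) and (10), the restrictions of $\widehat{1_{[0,t]}f}$ to $(-\infty,0)$ are bounded in $L^2(|\lambda|^{-\alpha}(1+|\lambda|)d\lambda)$. They converge to $\hat f$ as distributions. So $\hat f$ is given on $(-\infty,0)$ by a function in this weighted space.

Let $\hat g$ be that function extended by zero, and put $h=f-g$. Then $g\in Y$, and $h$ has spectrum in $[0,\infty)$. Put
$$\hat\psi_+(k)=\hat\psi_0(k)+i\hat g(-|k|^{2s}),\qquad w(t)=\psi(t)-e^{-itH}\psi_+ .$$
Then $\psi_+\in H^s$, and (2) gives
$$\hat w(t,k)=-i\,\widehat{f_t}(-|k|^{2s}). \tag{11}$$

The Poisson extension of $h$ is holomorphic in $\mathbb C_+$ and is $O(1+(\operatorname{Im}z)^{-1/2})$. For $0<\arg\lambda<\pi/2$, rotating the contour gives
$$\int_0^\infty e^{i\lambda\tau}h(t+\tau)\,d\tau=i\int_0^\infty e^{-\lambda y}h(t+iy)\,dy .$$
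To justify this, apply it first to $h(\cdot+i\epsilon)$ and let $\epsilon\downarrow0$. Letting $\operatorname{Im}\lambda\downarrow0$, we obtain $\widehat{h_t}(-\lambda)=i\mathcal L_th(\lambda)$ as distributions on $\lambda>0$. The same identity for $\bar g$ reads $\widehat{g_t}(\lambda)=-i\mathcal L_tg(\lambda)$. Substituting in (11),
$$\hat w(t,k)=\hat v(t,k)-i\,\widehat{g_t}(|k|^{2s})-i\,\widehat{g_t}(-|k|^{2s}).$$
By (H1), $\|g_t\|_Y$ is bounded and tends to zero. Now use (10). ∎

**Lemma 7.** *Every sequence $t_n\to\infty$ has a subsequence for which there is $\phi\in\mathcal S$ with the following properties:*

- *$\hat v(t_n,k)\to\hat\phi(k)$ for all $k\ne0$;*
- *$v(t_n)\to\phi$ in $X$;*
- *$q(t_n+t)\to\phi(0)e^{i\omega t}$ locally uniformly in $t$, where $\omega$ is the frequency of $\phi$ if $\phi\neq0$.*

*Proof.* Since $\psi$ is bounded in $H^s$ and $\partial_t\psi$ is bounded in $H^{-s}$, interpolation shows that $q$ is uniformly continuous on $[0,\infty)$. Along a subsequence, $q(t_n+\cdot)\to Q$ locally uniformly. Put $\Phi=F(Q)$.

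As $g(t_n+\cdot)\rightharpoonup0$ in $L^2$, the spectrum of $\Phi$ lies in $[0,\infty)$. Its Poisson extension $\Phi(z)$ is therefore bounded, holomorphic and continuous up to $\mathbb R$. For $k\ne0$ put
$$\Psi(z,k)=\int_0^\infty e^{-y|k|^{2s}}\Phi(z+iy)\,dy .$$
By dominated convergence, $\hat v(t_n+t,k)\to(2\pi)^{-1/2}\Psi(t,k)$ for each $t\in\mathbb R$. By Fatou's lemma, $\sup_t\|\Psi(t,\cdot)\|_2<\infty$.

This convergence also holds in $L^1(dk)$ and in $L^2(|k|^{2s}dk)$. On $|k|>\epsilon$ this follows from the bound $|\hat v|\le C|k|^{-2s}$. On $|k|\le\epsilon$ both norms are uniformly small, by the $L^2$ bound. So $v(t_n+t)$ converges in $X$. Since free waves tend to zero uniformly, Lemma 6 gives
$$Q(t)=\frac1{2\pi}\int_{\mathbb R}\Psi(t,k)\,dk. \tag{12}$$

For each $k\neq0$, the function $\Psi(\cdot,k)$ is the Poisson integral of its boundary values. Minkowski's inequality and Cauchy's formula give $\|\Psi(z,\cdot)\|_2\le C$ and $\|\partial_z\Psi(z,\cdot)\|_2\le C/\operatorname{Im}z$. Integration by parts gives
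$$\Phi(z)=|k|^{2s}\Psi(z,k)-i\partial_z\Psi(z,k).$$
Taking the $L^2$ norm over $|k|^{2s}\le1/\operatorname{Im}z$, we obtain
$$|\Phi(z)|\le C(\operatorname{Im}z)^{-1+1/(4s)}=C(\operatorname{Im}z)^{-(1+\alpha)/2}.$$

Since $(1+\alpha)/2>\alpha$, Fubini's theorem applies in (12). Using $\frac1{2\pi}\int e^{-y|k|^{2s}}dk=\kappa y^{\alpha-1}/\Gamma(\alpha)$, we get $Q=I_\alpha(\kappa\Phi)$.

Apply Theorem 5 to $\kappa\Phi$ and $\kappa a$. Either $Q=0$ and $\Psi=0$, or $Q=ce^{i\omega t}$ with $\omega^\alpha=\kappa a(|c|^2)$. In the second case $\Psi(0,k)=F(c)/(|k|^{2s}+\omega)=\sqrt{2\pi}\,\hat\phi_c(k)$. ∎

Lemmas 6 and 7 prove Theorem 1(a).

For (b), note that $\|G_\omega\|_2^2=-\partial_\omega G_\omega(0)=\alpha G_\omega(0)/\omega$. Hence $\|G_\omega\|_{\dot H^s}^2=G_\omega(0)-\omega\|G_\omega\|_2^2=G_\omega(0)/(2s)$. For $\phi\in\mathcal S$ this gives
$$E(\phi)=e(|\phi(0)|^2),\qquad e(\rho)=\frac{\rho a(\rho)}{2s}-W(\rho).$$

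Along a subsequence as in Lemma 7, $e^{-it_nH}\psi_+\rightharpoonup0$ in $H^s$. Conservation of energy gives $E(\psi)=\|\psi_+\|_{\dot H^s}^2+E(\phi)$. So $e$ is constant on the set of limit points of $|q(t)|^2$ as $t\to\infty$. This set is a compact interval, and $a>0$ at its nonzero points.

If the interval has interior, then $e'=0$ there, that is, $\rho a'=(2s-1)a$. Since $a$ is real analytic on $(0,\infty)$, it would follow that $a=b\rho^{2s-1}$ with $b>0$. This case is excluded, so $|q(t)|^2$ has a limit $\rho_+$.

Let $\phi_+\in\mathcal S$ be the element with $\phi_+(0)=\sqrt{\rho_+}$. If $\rho_+=0$, take $\theta=0$. Otherwise let $\omega$ be the frequency of $\phi_+$, and let $\theta_0$ be a continuous argument of $q(t)$ for large $t$. Lemma 7 gives $v(t)-e^{i\theta_0(t)}\phi_+\to0$ in $X$. It also gives $\theta_0(t+\tau)-\theta_0(t)\to\omega\tau$ locally uniformly in $\tau$. For large $t$ take $\theta(t)=\int_{t-1/2}^{t+1/2}\theta_0$. Then $\theta-\theta_0\to0$ and $\dot\theta\to\omega$. ∎

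## 5. Proof of Theorem 2

Now $s=1$ and $\alpha=\kappa=1/2$. The kernel in (3) is $e^{i\pi/4}/(2\sqrt{\pi t})$, $t>0$. Its Fourier multiplier is $1/(2\sqrt\lambda)$ for $\lambda>0$ and $i/(2\sqrt{|\lambda|})$ for $\lambda<0$.

The substitution $\lambda=-k^2$ shows that, for $u\in H^1$, the trace $t\mapsto(e^{-itH}u)(0)$ has norm at most $C\|u\|_{H^1}$ in $\dot H^{1/4}\cap\dot H^{3/4}$, and hence in $L^4\cap L^\infty$.

We must show that $\|r(t)\|_2\to0$.

### 5.1. The case $a(\rho_+)\le0$

Here $\rho_+=0$. By (10), (11) and (H1), it suffices to prove $f\in\dot H^{-1/4}$. Since (E2) is excluded, either $a\le0$ near $0$, or $a=O(\rho^\sigma)$ with $\sigma>1$. Restart (3) at a large time $T$, with free term $q^T(t)=(e^{-i(t-T)H}\psi(T))(0)$.

If $a\le0$ near $0$, we use the argument of [7]. For $u=1_{[T,T']}f$, the number $\int\bar uq$ is real and nonpositive. Insert (3) and take real and imaginary parts. This gives
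$$\|u\|_{\dot H^{-1/4}}^2\le4\Big|\int\bar u\,q^T\Big|\le C\|u\|_{\dot H^{-1/4}} .$$
Now let $T'\to\infty$.

If $a=O(\rho^\sigma)$ with $\sigma>1$, Theorem 1 and the Gagliardo–Nirenberg inequality give $\|q^T\|_{L^\infty(T,\infty)}\to0$. Hence $\|q^T\|_{L^{4\sigma}(T,\infty)}\to0$. On $(T,T')$, the Hardy–Littlewood–Sobolev inequality gives
$$\|q\|_p\le\|q^T\|_p+C_p\|q\|_{4\sigma}^{2\sigma}\|q\|_p,\qquad 2<p<\infty .$$
With $p=4\sigma$, a continuity argument makes $\|q\|_{L^{4\sigma}(T,\infty)}$ small. Taking $p=4$ then gives $q\in L^4$. So $f\in L^{4/3}\subset\dot H^{-1/4}$.

### 5.2. The case $a(\rho_+)>0$

Put $\omega=a(\rho_+)^2/4$ and $\gamma=\rho_+a'(\rho_+)/a(\rho_+)$, with $\gamma=0$ if $\rho_+=0$. By hypothesis $\gamma\notin[1/\sqrt2,1]$. We will show that the low-frequency part of $q$ lies in $L^3$, and then that this prevents mass from concentrating at $k=0$.

**Step 1: a form of (3) with integrable kernels.** For $t>0$ put
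$$\Lambda(t)=\frac{e^{i\pi/4}e^{-t}}{2\sqrt{\pi t}},\qquad L(t)=-\frac1\pi\int_0^1e^{-xt}\sqrt{\frac x{1-x}}\,dx,$$
and extend both by zero. Then $|L(t)|\le C(1+|t|)^{-3/2}$ and $\int L=-1$. The Laplace transforms of $\Lambda$ and $\delta+L$ are $e^{i\pi/4}/(2\sqrt{p+1})$ and $\sqrt{p/(p+1)}$. Convolving (3) with $\delta+L$ gives
$$q+L*q=\Lambda*F(q)+g_1,\qquad g_1=(\delta+L)*(1_{t\ge0}\,q^0), \tag{13}$$
where $q^0(t)=(e^{-itH}\psi_0)(0)$.

The multiplier of $\delta+L$ is bounded by $\min(1,|\lambda|^{1/2})$. So $g_1\in\dot H^{-1/4}$ by (H1), and $(\delta+L)*q^0\in H^{3/4}$. For $t\ge0$ these two functions differ by $O((1+t)^{-1/2})$. Hence the sequence $b_j=\sup_{[j,j+1]}|g_1|$ belongs to $\ell^3(\mathbb Z)$.

**Step 2: distance to solitary waves.** Put
$$Q_c(t)=ce^{i\omega(c)t},\qquad \omega(c)=\max\big(a(|c|^2)^2/4,\ \omega/2\big).$$
If $|c|^2$ is near $\rho_+$, then $Q_c$ solves (13) with $g_1=0$. Also $Q_c(t+\tau)=Q_{Q_c(\tau)}(t)$. For $c,c'$ in a bounded set, $|Q_c(t)-Q_{c'}(t)|\le C(1+|t|)|c-c'|$. Define
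$$d_j=\sup_{0\le t\le1}|q(j+t)-Q_{q(j)}(t)|,\qquad j\in\mathbb Z .$$
This sequence is bounded and vanishes for $j\le-2$. By Lemma 7 it tends to $0$ as $j\to\infty$.

For a nonnegative sequence $x$ put $x_j^*=\sup_n(1+|n|)^{-2/5}x_{j+n}$. Then $x^{**}=x^*$. Since $6/5>1$, we have $x^*\in\ell^3$ whenever $x\in\ell^3$.

Comparing the approximations on consecutive unit intervals gives
$$|q(j+t)-Q_{q(j)}(t)|\le C(1+|t|)\sum_{|n|\le|t|+1}d_{j+n}\le C(1+|t|)^3d_j^*. \tag{14}$$
Call a Schwartz function *low* if its spectrum lies in $(-\omega/2,\omega/2)$. For low $\varphi$ we have $\varphi*Q_c=0$, so (14) gives
$$\sup_{[j,j+1]}|\varphi*q|\le C_\varphi\,d_j^*. \tag{15}$$
Fix a low $\chi$ such that convolution with $\chi$ has multiplier $1$ near $0$.

**Step 3: there is $C$ such that $d_j\le\frac12d_j^*+Cb_j^*$ for all large $j$.**

If not, there is a sequence of indices $j\to\infty$ along which $d_j>d_j^*/2$, $b_j^*/d_j\to0$ and $q(j)\to c$, where $|c|^2=\rho_+$. After a constant phase rotation, $c\ge0$. Put
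$$\eta_j=\big(q(j+\cdot)-Q_{q(j)}\big)/d_j .$$
By (14) and (15),
$$|\eta_j(t)|\le C(1+|t|)^3,\quad|\chi*\eta_j(t)|\le C(1+|t|)^{2/5},\quad\eta_j(0)=0,\quad\sup_{[0,1]}|\eta_j|=1. \tag{16}$$

Write $L=L_1+L*\chi$. The function $L_1$ is bounded. It decays rapidly, because its Fourier transform is smooth with integrable derivatives of all positive orders. By (13),
$$\eta_j+L_1*\eta_j+L*(\chi*\eta_j)=\Lambda*\frac{F(q(j+\cdot))-F(Q_{q(j)})}{d_j}+\frac{g_1(j+\cdot)}{d_j}.$$
The last term tends to zero locally uniformly. The convolution terms are locally equicontinuous, by (16) and continuity of translations in weighted $L^1$ spaces. Here we use $(1+|t|)^{2/5}L\in L^1$.

So a subsequence converges locally uniformly to a function $\eta$ that satisfies (16). By dominated convergence,
$$\eta+L_1*\eta+L*(\chi*\eta)=2\sqrt\omega\;\Lambda*\big[(1+\gamma)\eta+\gamma e^{2i\omega t}\bar\eta\big]. \tag{17}$$

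Write $\eta(t)=e^{i\omega t}\xi(\omega t)$. Let $\mu(\nu)=\sqrt{1+\nu}$ for $\nu\ge-1$ and $\mu(\nu)=-i\sqrt{-1-\nu}$ for $\nu<-1$. Taking Fourier transforms in (17) gives
$$(\mu(\nu)-1-\gamma)\,\hat\xi=\gamma\,\widehat{\bar\xi}\qquad\text{on }\{\nu\ne-1\}. \tag{18}$$
Combining (18) with its conjugate, we get $D\hat\xi=0$ on $\{\nu\ne\pm1\}$, where
$$D(\nu)=(\mu(\nu)-1-\gamma)\big(\overline{\mu(-\nu)}-1-\gamma\big)-\gamma^2 .$$
Up to normalization, this is the determinant studied in [3].

For $|\nu|\le1$ put $S=\sqrt{1+\nu}+\sqrt{1-\nu}\in[\sqrt2,2]$. Then
$$D=\tfrac12(S-2)(S-2\gamma).$$
Since $\gamma\notin[1/\sqrt2,1]$, the only zero of $D$ in $[-1,1]$ is $\nu=0$, and its order is exactly two. For $\nu>1$, $\operatorname{Im}D=0$ forces $\sqrt{1+\nu}=1+\gamma$, and then $D=-\gamma^2\ne0$. Finally $D(-\nu)=\overline{D(\nu)}$. Therefore
$$\xi(\tau)=p_-(\tau)e^{-i\tau}+p_0(\tau)+p_+(\tau)e^{i\tau},$$
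where $p_\pm,p_0$ are polynomials and $\deg p_0\le1$.

We have $\chi*\eta=p_-(\omega t)$, so $p_-$ is constant by (16). The left side of (17) annihilates constants, and convolution with $\Lambda$ is injective on polynomials. Hence
$$(1+\gamma)p_-+\gamma\bar p_+=0 .$$
If $\gamma=0$, this gives $p_-=0$, and (18) near $\nu=1$ gives $p_+=0$. If $\gamma\ne0$, it shows that $p_+$ is constant, and (18) gives $(\sqrt2-1-\gamma)p_+=\gamma\bar p_-$. Since $D(1)\ne0$, again $p_\pm=0$.

So $\xi=p_0$, and (18) reads
$$p_0-\tfrac i2p_0'=(1+\gamma)p_0+\gamma\bar p_0 .$$
Since $p_0(0)=\eta(0)=0$, we get $p_0'(0)=0$. Thus $\eta=0$, which contradicts (16).

**Step 4: conclusion.** By Step 3, $d\le\frac12d^*+Cb^*+x$ for a finitely supported nonnegative sequence $x$. Applying $*$ gives $d^*\le2Cb^*+2x^*\in\ell^3$. By (15), $\varphi*q\in L^3$ for every low $\varphi$.

Choose a low $\varphi$ with $\varphi*\Lambda=\chi$, and put $u=\varphi*q\in L^3$. By (13),
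$$f=(f-\chi*f)+(u+L*u)-\varphi*g_1 .$$
We estimate the three contributions to $\hat v(t,k)=\mathcal L_tf(k^2)$.

Since $\int\chi=1$ and $\int t\chi=0$, we have $\|P_y-P_y*\chi\|_1\le C\min(1,y^{-2})$. So the first contribution is $O(1)$.

Since $\int L=-1$,
$$\|P_y+L*P_y\|_{3/2}\le Cy^{-1/3}\int_0^\infty|L(\tau)|\min(1,\tau/y)\,d\tau\le Cy^{-5/6}.$$
By Hölder's inequality the second contribution is $O(|k|^{-1/3})$.

The third is at most $C\int|\hat g_1(\lambda)|(k^2+|\lambda|)^{-1}d\lambda$. This function belongs to $L^2(dk)$, by (H2) with $m=-1/4$.

All three bounds are independent of $t$. Use them for $|k|\le1$, and use $|\hat v|\le Ck^{-2}$ for $|k|>1$. Then $\hat v(t,\cdot)$ is dominated by a fixed $L^2$ function. So the convergence in Lemma 7 also holds in $L^2$, and Lemma 6 gives $\|r(t)\|_2\to0$. ∎

## 6. Proof of Theorem 3

Costin, Costin, Lebowitz and Rokhlenko [15] found linear time-periodic point potentials that fail to ionize. We construct a potential of this kind that is a function of $|q|^2$.

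Put $m_n=(1+n)^\alpha/\kappa$ for $n\ge0$. Work in the space of real sequences $(x_n)_{n\ge1}$ with $\sum2^n|x_n|<\infty$, and set $x_0=0$. Consider
$$(1+\epsilon^2)x_n-\epsilon(x_{n-1}+x_{n+1})=\frac{b\,x_n}{m_n-m_0}\quad(n\ge1),\qquad x_1=1. \tag{19}$$
At $\epsilon=0$ a solution is $x=e_1$, $b=m_1-m_0$. The derivative of the system with respect to $(b,(x_n)_{n\ge2})$ is diagonal. Its entries are $-1/(m_1-m_0)$ and $(m_n-m_1)/(m_n-m_0)$ for $n\ge2$, so it is invertible. For small $\epsilon>0$, the implicit function theorem gives a solution with
$$x=e_1+\epsilon\,\frac{m_2-m_0}{m_2-m_1}\,e_2+O(\epsilon^2),\qquad b=m_1-m_0+O(\epsilon^2).$$

Put $c_0=-\epsilon/b$ and $c_n=x_n/(m_n-m_0)$ for $n\ge1$. The series
$$\psi(t)=\sum_{n\ge0}m_nc_n\,e^{i(1+n)t}\,G_{1+n}$$
converges in $C(\mathbb R;H^s)$. It solves $i\partial_t\psi=H\psi-f\delta$, with
$$q=\sum c_ne^{i(1+n)t},\qquad f=\sum m_nc_ne^{i(1+n)t}.$$
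Equation (19) and the choice of $c_0$ say that $(1+\epsilon^2-2\epsilon\cos t)(f-m_0q)=bq$. Thus
$$f=U(\cos t)\,q,\qquad U(y)=m_0+\frac b{1+\epsilon^2-2\epsilon y},$$
and $U,U'>0$ on $[-1,1]$.

Also $|q|^2=R(\cos t)$, where $R=\sum_{n,n'}c_nc_{n'}T_{|n-n'|}$ and $T_n$ are the Chebyshev polynomials. The function $R$ is smooth on $[-1,1]$. Since $|T_n'|\le n^2$ there,
$$R=c_1^2+O(\epsilon),\qquad R'=2c_1\epsilon\Big(\frac1{m_2-m_1}-\frac1{m_1-m_0}\Big)+O(\epsilon^2).$$
The sequence $m_n$ is strictly concave, so $R>0$ and $R'>0$ for small $\epsilon>0$.

Define $a=U\circ R^{-1}$ on $R([-1,1])$, and extend it to a bounded smooth function on $[0,\infty)$ with $a'>0$. Then $\psi$ is a $2\pi$-periodic solution of (1), and $|q|$ is not constant.

If Theorem 1(a) held for $\psi$, then $\psi(0)=\psi(2\pi n)$ would be a uniform limit of elements of $\mathcal S$. It would therefore equal $\phi_{q(0)}$. By uniqueness $|q|$ would be constant, a contradiction. ∎
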